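\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\red}{Red}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\bfa}{\mathbf a}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathsf h}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ar}{\mathcal A}
\newcommand{\Bo}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Large Macdonald and Fomin--Kirillov words]{The scaling limit of the Macdonald and Fomin--Kirillov distributions on reduced words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine Macdonald's reduced word identity for the reverse permutation by recording the letter in a given position. We then find the scaling limit of a random reduced word for this permutation, chosen with weight $\prod_j(x+a_j)$, whenever $x/n$ has a finite limit. The trajectories of the wires and the density of the crossings are explicit. They form a one-parameter family joining the limit of Young's Markov growth process to the sine curves of uniform sorting networks.
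\end{abstract}
\maketitle

\section{Introduction and notation}

Macdonald's identity evaluates a weighted count of reduced words, and so normalizes a probability distribution on them. In this paper we refine the identity for the reverse permutation and determine the shape of a typical word. We begin with the notation needed to state the results.

\subsection{Reduced words and their weights}

Let $s_i=(i,i+1)$, let $w_0\in S_n$ be the reverse permutation, and put $L=\binom n2$. The set $\red(w_0)$ consists of the words $\bfa=(a_1,\dots,a_L)$ with $s_{a_1}\cdots s_{a_L}=w_0$. After $j$ crossings, wire $i$ of the wiring diagram lies in row $(s_{a_1}\cdots s_{a_j})^{-1}(i)$, counted from the top. Divide this row by $n$, attach it to the time $\tau=2j/L-1$, and interpolate linearly. The result is the \emph{trajectory} $X_i\colon[-1,1]\to[0,1]$.

For an integer $x\ge0$ let $\mu_x(\bfa)=\prod_j(x+a_j)$. Macdonald \cite[(6.11)]{Mac} for $x=0$, and Fomin and Kirillov \cite{FK} in general, proved that
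\[
\sum_{\bfa\in\red(w_0)}\mu_x(\bfa)=L!\prod_{1\le i<j\le n}\frac{2x+i+j-1}{i+j-1}.
\]
Young \cite{Y} proved Macdonald's identity bijectively for dominant permutations, and obtained a Markov growth process which samples from $\mu_0$. He asked for the limiting behavior of its output for $w_0$, and more ambitiously for that of $\mu_x$.

\subsection{The limiting curves}

Fix $\chi\ge0$ and put $\gamma=1+2\chi$. Let $N=\sum_zN_ze_z$ be a finitely supported nonnegative vector indexed by $z\in[-1,1]$, whose sum satisfies $\chi<|N|<\chi+1$. The statements of our results use only $N=(\chi+h)e_\tau$, which we abbreviate to $(\tau,h)$. Put $G(s)=\sum_zN_z/(s^2+z^2)$ and
\begin{equation}\label{eq:r}
\begin{gathered}
r=r(N)=\inf\Big\{s>0:\ (1+s^2)G(s)+\frac{\chi(1+\chi)}{s^2G(s)}<\gamma\Big\},\\
\eta=r\big(2(1+r^2)G(r)-\gamma\big).
\end{gathered}
\end{equation}
Both terms on the left of the inequality are nonincreasing in $s$. If $r>0$, as is always the case for $\chi>0$, then $r$ is the unique solution of the corresponding equation. In all cases $\eta^2+\gamma^2=1+r^2$.

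For $0<c<1$ put $\rho=\sqrt{\gamma^2/c^2-1}$. When $r\le\rho$, choose a sign and set
\begin{equation}\label{eq:angles}
p=\pm\sqrt{\rho^2-r^2},\qquad \sigma_z=\frac z{\sqrt{\rho^2+z^2}},\qquad \psi_z=\arg(\sigma_zp+\ii r)\in[0,\pi].
\end{equation}
Let $\psi=\arg(cp+\ii\eta)$, taken in $[-\frac\pi2,\frac\pi2]$ for the sign $+$ and in $[\frac\pi2,\frac{3\pi}2]$ for the sign $-$. Finally, let
\begin{equation}\label{eq:theta}
\theta^\pm(N;c)=\frac{\psi+\psi_1}{2\pi}-\frac1{\pi c}\sum_z\frac{N_z}{\rho^2+z^2}\Big((1+\rho^2)\sigma_z\psi_z+\frac{(1-z^2)\,rp}{r^2+z^2}\Big).
\end{equation}

\begin{definition}\label{def:X}
For $(c,\theta)\in(0,1)^2$, let $X_{c,\theta}(\tau)$ be the number $h\in(0,1)$ for which $\theta^+(\tau,h;c)$ or $\theta^-(\tau,h;c)$ is congruent to $\theta$ modulo $1$.
\end{definition}

Lemma~\ref{lem:curves} shows that this number exists, is unique, and is continuous in $\tau$.

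\subsection{Results}

Our first result refines the identity $\sum\mu_0(\bfa)=L!$.

\begin{theorem}\label{thm:exact}
Let $1\le i<n$, $0\le t\le1$ and $\tau=2t-1$. Then
\begin{multline*}
\sum_{j=1}^L\binom{L-1}{j-1}t^{j-1}(1-t)^{L-j}\sum_{\bfa\in\red(w_0),\ a_j=i}\mu_0(\bfa)\\
=(L-1)!\,\frac{4i}\pi\int_0^\infty\frac{s^2}{(s^2+\tau^2)^2}\;\PP\Big(\mathrm{Bin}\Big(n,\frac{s^2+\tau^2}{s^2+1}\Big)>i\Big)\,ds.
\end{multline*}
\end{theorem}

Equations \eqref{eq:intensity} and \eqref{eq:Ksum} below give the analogous refinement for every $x$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\to\infty$ and $x/n\to\chi\in[0,\infty)$. Choose $\bfa\in\red(w_0)$ with probability proportional to $\mu_x(\bfa)$. The following weak limits hold in probability.
\begin{enumerate}
\item The measure $\frac1n\sum_i\delta_{X_i}$ on $C[-1,1]$ converges to the law of $X_{c,\theta}$, where $(c,\theta)$ is uniform on $(0,1)^2$.
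\item The measure $\frac1L\sum_j\delta_{(2j/L-1,\,a_j/n)}$ converges to the measure on $[-1,1]\times[0,1]$ with density
\[
\frac{2(\chi+h)}\pi\Big(\frac r{r^2+\tau^2}+\frac1\tau\arctan\frac\tau r\Big),\qquad r=r(\tau,h).
\]
Where $r=0$ this is read as $h/|\tau|$.
\end{enumerate}
\end{theorem}

In particular, the matrix of the partial permutation at time $\tau$ converges to the law of $(X_{c,\theta}(-1),X_{c,\theta}(\tau))$.

The two ends of the family are easy to describe. Note that $|cp+\ii\eta|^2=(1-c^2)(1+r^2)$. As $\chi\to\infty$ with $c$ fixed, we get $\theta^\pm=\frac\psi{2\pi}+\frac{1-\tau}4+o(1)$ and $2h-1=\sqrt{1-c^2}\sin\psi+o(1)$. These are the sine curves of the uniform model \cite{D}. For $\chi=0$ we get
\[
X_{c,\theta}(-1)=\theta=\frac{\psi-\sin\psi\cos\psi}\pi,\qquad X_{c,\theta}(0)=(1-c^2)\sin^2\psi ,
\]
so the flattened half-ellipse seen in the simulations of \cite{Y} is an arch of a cycloid.

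\subsection{Literature review}

Billey, Holroyd and Young \cite{BHY} extended the bijection of \cite{Y} to all permutations, to the Fomin--Kirillov identity, and to $q$-analogues. For the uniform distribution, the limiting density of crossings is due to Angel, Holroyd, Romik and Vir\'ag \cite{AHRV}. The limiting trajectories were established by Dauvergne \cite{D}, building on \cite{ADHV,GR,DV}. Those papers use the Edelman--Greene bijection and stationarity in time. The weight $\mu_x$ is not stationary, and we use neither tool. Limits of a different model, built from non-reduced pipe dreams, appear in \cite{MPPY}.

We borrow several ideas. Section~\ref{sec:defs} uses the Yang--Baxter description of Schubert polynomials \cite{FS,FKYB}, in the manner of Baxter's $Z$-invariance \cite{Bax}. Comparing the flux of wires in a local limit with the fact that two wires cross once is a method of \cite{DV,D}. Our version of it, in Section~\ref{sec:local}, is modelled on Ivanov's argument for minimal fillings \cite{I}. In Section~\ref{sec:curve} we compute the flux from a conservation law, and find an arcsine distribution, as Dauvergne did for the local speeds.

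\section{Definitions}\label{sec:defs}

Let $n'=n+x$ and $w=1^x\times w_0\in S_{n'}$. Adding $x$ to every letter turns $\mu_x$ into the weight $\mu_0$ on $\red(w)$.

The nilCoxeter algebra has generators $u_i$, which satisfy the braid relations and $u_i^2=0$, and a basis $u_v$ indexed by $v\in S_{n'}$. Let $*$ reverse products. Put $\Sch(y)=\sum_v\Sch_v(y_1,\dots,y_{n'})u_v$, where $\Sch_v$ is the Schubert polynomial. We use the following facts \cite{Mac,FS}. Each $\Sch_v$ has nonnegative coefficients and does not involve $y_{n'}$. Divided differences act by $\partial_i\Sch=\Sch u_i$. If $v$ has length $l$, then
\begin{equation}\label{eq:mac}
\Sch_v(t,\dots,t)=\frac{t^l}{l!}\sum_{\bfa\in\red(v)}\mu_0(\bfa).
\end{equation}

For $z,z'\in[-1,1]^{n'}$ define
\[
\Psi(z,z')=[u_w]\;\Sch(1+z)\Sch(1-z')^*=\sum_{v\in1^x\times S_n}\Sch_v(1+z)\Sch_{wv}(1-z').
\]
With $R=1+(z_{i+1}-z_i)u_i$, the rule for divided differences gives
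\begin{equation}\label{eq:exchange}
\Sch(1+z)R=\Sch(1+s_iz),\qquad R\,\Sch(1-s_iz)^*=\Sch(1-z)^*.
\end{equation}
Hence $\Psi(z,z)$ is symmetric in $z$. As it does not involve $z_{n'}$, it is a constant $\Psi_0>0$.

\begin{definition}
Let $P_z$ be the probability measure on $1^x\times S_n$ given by $P_z(v)=\Sch_v(1+z)\Sch_{wv}(1-z)/\Psi_0$.
\end{definition}

Attach to the letters of a $\mu_x$-random word the order statistics of $L$ independent uniform times in $[-1,1]$. By \eqref{eq:mac}, the partial permutation at time $\tau$ then has law $P_{(\tau,\dots,\tau)}$.

Now fix a finite set $Z\subset[-1,1]\setminus\{0\}$, and view $z\in Z^{n'}$ as a monotone lattice path in $\mathbb N^Z$ with steps $e_{z_1},e_{z_2},\dots$. For a point $N$ of the path and $v\sim P_z$, let $J(N)=\{v(1),\dots,v(|N|)\}$. We call this the set of wires \emph{above} $N$.

If $z_i<z_{i+1}$, expanding $[u_w]\,\Sch(1+z)R\,\Sch(1-s_iz)^*$ into its nonnegative terms couples $P_z$ with $P_{s_iz}$. The two permutations are equal, or the second is obtained by creating an inversion in positions $i,i+1$. In the latter case we say that the unit square between the two paths holds a \emph{crossing}. Since the last step of a path may be changed freely, it follows that the law of $J(N)$ depends only on $N$.

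For $a<b$ in $Z$, an \emph{$(a,b)$-sheet} is a triangle $\{N=N_0+ie_a+je_b: i,j\ge0,\ |N|\le n'\}$. Move a path across it one square at a time, from the side parallel to $e_a$ to the side parallel to $e_b$. Insert a factor $R$ for each square, and expand. This couples all the sets $J(N)$ on the sheet, and by \eqref{eq:exchange} each intermediate path $z$ carries the law $P_z$. The order of the moves does not matter, because distant generators commute. Two sheets which are crossed in succession are coupled in the same way.

\section{A determinantal formula}

Write $\hh_d$ and $\mathsf e_d$ for the complete and elementary symmetric polynomials. The symbol $\oint$ includes the factor $1/2\pi\ii$, and refers to a large circle unless we say otherwise.

\begin{lemma}\label{lem:det}
We have
\[
\sum_{v\in 1^x\times S_n}\Sch_v(y)\Sch_{wv}(y')=\det\big[\hh_{n-2i+j}(y_1,\dots,y_{x+i},y'_1,\dots,y'_{x+i})\big]_{i,j=1}^n .
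\]
\end{lemma}

\begin{proof}
Call the determinant $D$. At $y'=0$ it equals $\Sch_w(y)$, by Wachs's formula \cite{W}. We claim that $\partial_kD=\partial'_kD$ for all $k$, where $\partial_k'$ acts on $y'$. Both sides vanish unless $k=x+i$ with $1\le i<n$. In that case both operators act on row $i$ alone. They lower its subscripts by one and adjoin the variable $y_{k+1}$ or $y'_{k+1}$ respectively. The two new rows differ by $y_{k+1}-y'_{k+1}$ times row $i+1$, which proves the claim.

The coefficient of $\Sch_v(y')$ in $D$ is therefore $\partial'_vD|_{y'=0}=\partial_{v^{-1}}\Sch_w(y)$. This is $\Sch_{wv}(y)$ for $v\in1^x\times S_n$, and zero otherwise.
\end{proof}

Let $V$ be the span of $(1+\zeta)^{n+2x+j}$ for $0\le j<n$. By the lemma, $\Psi(z,z')$ is the determinant, in this basis, of the functionals
\begin{equation}\label{eq:rows}
f\longmapsto\oint\frac{f(\zeta)\,d\zeta}{\prod_{d\le k}(\zeta-z_d)(\zeta+z'_d)},\qquad x<k\le n'.
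\end{equation}
We call \eqref{eq:rows} \emph{row $k$}, and identify it with the rational function which multiplies $f$. Put $\Pi_k(Y)=\prod_{d\le k}(Y-z_d^2)$, where $Y=\zeta^2$. When $z'=z$ the rows are $1/\Pi_k$, and they are independent because $\Psi_0\ne0$. For $x\le j<n'$, let $f_j\in V$ be determined by $\oint f_j\,d\zeta/\Pi_k=\delta_{k,j+1}$. Equivalently, the odd part of $f_j$ is $\zeta\Pi_j$ up to terms of degree less than $2x$. Define
\[
K(k,j)=\oint\frac{\zeta f_j(\zeta)}{\Pi_k(\zeta^2)}\,d\zeta .
\]

Suppose that $z'=s_iz$. A divided difference $\partial_i$ in the first argument of $\Psi$ changes row $i$ to $(\zeta+z_i)/\Pi_{i+1}$, while every other row $k$ is $1/\Pi_k$. Thus
\begin{equation}\label{eq:one}
[u_w]\;\Sch(1+z)\,u_i\,\Sch(1-s_iz)^*=\Psi_0\,K(i+1,i-1).
\end{equation}
For constant $z=(\tau,\dots,\tau)$ and $\tau=2t-1$, this and \eqref{eq:mac} give the intensity of the letter $i$ at time $\tau$:
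\begin{equation}\label{eq:intensity}
\frac L2\sum_j\binom{L-1}{j-1}t^{j-1}(1-t)^{L-j}\,\PP(a_j=i)=(x+i)\,K(x+i+1,x+i-1).
\end{equation}

Let $C_r$ be the contour which runs along the real axis from $r$ to a large number $R_0$, along the upper half circle to $-R_0$, and along the real axis to $-r$. For a rational function $F$ with no poles in $(-\infty,0]$, put
\[
\kappa_r(F)=\frac1\pi\int_{C_r}s^2F(-s^2)\,ds .
\]
This is $\frac2\pi\int_r^\infty s^2F(-s^2)\,ds$ if $F=O(Y^{-2})$, and $-\frac2\pi\int_0^rs^2F(-s^2)\,ds$ if $F$ is a polynomial.

\begin{proposition}\label{prop:kernel}
Let $x/n\to\chi$ and $z\in Z^{n'}$. Suppose that $\frac1n\sum_{d\le j}e_{z_d}\to N$, where $\chi<|N|<\chi+1$, and that $F=\Pi_j/\Pi_k$ does not depend on $n$. Then $K(k,j)\to\kappa_{r(N)}(F)$.
\end{proposition}

\begin{proof}
\emph{Case 1: $x=0$.} Write $f_j=E(Y)+\zeta\Pi_j(Y)$, so that $K(k,j)=\oint E\,dY/\Pi_k$. Since $f_j$ vanishes to order $n$ at $-1$, the polynomial $E$ is the Taylor polynomial of $\sqrt Y\,\Pi_j$ at $1$ of degree $n-1$. That is,
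\[
E(Y')=\oint_{|Y-1|=1/2}\frac{\sqrt Y\,\Pi_j(Y)}{(Y-1)^n}\,\frac{(Y-1)^n-(Y'-1)^n}{Y-Y'}\,dY .
\]
Integrating the last fraction against $1/\Pi_k(Y')$ gives $\hh_{n-k}(Y-1,z_1^2-1,\dots,z_k^2-1)$. Substitute $s=\ii\sqrt Y$ and enlarge the contour. With $p_d=(s^2+z_d^2)/(s^2+1)$, we get
\begin{equation}\label{eq:K0}
\begin{gathered}
K(k,j)=\frac1\pi\int_{C_0}s^2F(-s^2)B(s)\,ds,\\
B(s)=p_1\cdots p_k\sum_{l\le n-k}\hh_l(1-p_1,\dots,1-p_k).
\end{gathered}
\end{equation}
For real $s$, the number $B(s)$ is the probability that independent geometric variables with means $1/p_1,\dots,1/p_k$ have sum at most $n$. Their total mean is $n(1+s^2)G(s)+o(n)$. By Chebyshev's inequality, $B(s)\to1$ for $|s|>r$ and $B(s)\to0$ for $|s|<r$. On the half circle, $|1-B|\le2^k\sum_{l>n-k}2^{k+l}(R_0^2-1)^{-l}$, which tends to zero if $R_0$ is large. Dominated convergence finishes this case.

\emph{Case 2: $\chi>0$.} If a polynomial with exponent set $I$ vanishes to order $|I|-1$ at $-1$, its coefficients are proportional to $(-1)^d/\prod_{d'\in I\setminus\{d\}}(d-d')$. Apply this to the element of $V$ whose only odd term of degree at least $2x$ is $\zeta^{2l+1}$, and expand $\Pi_j$ and $1/\Pi_k$ in powers of $Y$. Writing $(l)_x$ for the falling factorial, we obtain, for every $x\ge0$,
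\begin{equation}\label{eq:Ksum}
K(k,j)=\frac{(-1)^{k-j}}\pi\sum_{i=k-1}^{n'-1}\sum_{l=x}^{j}\frac{\alpha_i\beta_l}{i-l-\frac12},
\end{equation}
where
\begin{align*}
\alpha_i&=\frac{\hh_{i-k+1}(-z_1^2,\dots,-z_k^2)}{i!\,(n'-1-i)!\,(i-\frac12)_x},\\
\beta_l&=\mathsf e_{j-l}(z_1^2,\dots,z_j^2)\,(l)_x\,\Gamma(l+\tfrac32)\,\Gamma(n'-l-\tfrac12).
\end{align*}
Let $\alpha(t)$ and $\beta(t)$ be the sums $\sum\alpha_i$ and $\sum\beta_l$ with each $z_d^2$ replaced by $tz_d^2$. Then
\begin{equation}\label{eq:Kint}
K(k,j)=\frac{(-1)^{k-j}}\pi\int_{-1}^1v^{2(k-j)-4}\alpha(v^2)\beta(v^2)\,dv,
\end{equation}
where the path avoids $0$ by a small half circle.

Introduce variables $q$ and $\lambda$, and set
\[
y=\frac{(1-q)\lambda}q,\qquad e^\Phi=\frac{q^{n'}}{(\lambda-1)^x}\prod_{d\le j}(y+tz_d^2),\qquad Q=\frac{\prod_{d\le j}(y+tz_d^2)}{\prod_{d\le k}(y+tz_d^2)}.
\]
Use beta integrals for $\Gamma(l+\frac32)\Gamma(n'-l-\frac12)$ and $1/(i-\frac12)_x$, Cauchy's formula for $(l)_x$, and the identity $\sum_i\binom{n'-1}i\hh_{i-k+1}(b_1,\dots,b_k)=\hh_{n'-k}(1+b_1,\dots,1+b_k)$. They give
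\begin{align*}
\beta(t)&=n'!\,x!\int_0^1\!\oint\frac{(1-q)^{1/2}\,e^\Phi}{q^{3/2}(\lambda-1)}\,d\lambda\,dq,\\
\alpha(t)&=\frac1{(n'-1)!\,(x-1)!}\int_1^\infty\!\!\oint\frac{\lambda^{1/2}\,Q\,e^{-\Phi}}{q(\lambda-1)}\,dq\,d\lambda .
\end{align*}
The inner contours are a circle about $\lambda=1$, and a circle about $q=0$ of radius less than $1$. The second inner integral is a positive multiple of $\hh_{n'-k}(1-tz_1^2/\lambda,\dots,1-tz_k^2/\lambda)$, so $\alpha(t)>0$ for $0\le t\le1$.

The critical point equations for $\Phi$ are
\begin{equation}\label{eq:crit}
\mathcal N:=\sum_{d\le j}\frac y{y+tz_d^2}=n'(1-q)=\frac{x\lambda}{\lambda-1}.
\end{equation}
Eliminating $q$ and $\lambda$ gives $y(n'-\mathcal N)(\mathcal N-x)=\mathcal N^2$. This is the equation for $r^2$ in \eqref{eq:r}, for the parameters $\sqrt t\,z_d$ and $x/n$. So for $0\le t\le1$ there is a unique critical point $(q_*,\lambda_*)\in(0,1)\times(1,\infty)$. Draw both circles through it.

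Each factor $|(1-q)\lambda+qtz_d^2|$ is largest at $\lambda_*$ on the first circle, and smallest at $q_*$ on the second. For real arguments, $\Phi$ has negative second derivative in $q$ and positive second derivative in $\log(\lambda-1)$. Hence $\operatorname{Re}\Phi$ on the first contour, and $-\operatorname{Re}\Phi$ on the second, have a unique and nondegenerate maximum at the critical point. At the ends $q=0$ and $\lambda=1,\infty$, the integrands vanish to an order proportional to $n$. The saddle point formula therefore applies to both integrals. It is stable under small holomorphic changes of the phase, so it holds uniformly for $t$ in a complex neighborhood of $[0,1]$.

In the coordinates $\log\frac{1-q}q$ and $\log\lambda$, the Hessian of $\Phi$ is
\[
\begin{pmatrix}A_0-A_1&A_0\\A_0&A_0+A_2\end{pmatrix},\quad A_0=y\,\partial_y\mathcal N,\quad A_1=n'q(1-q),\quad A_2=\frac{x\lambda}{(\lambda-1)^2}.
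\]
Its determinant is $-A_1A_2\Delta$, where $\Delta=1+A_0/A_2-A_0/A_1$. In the product of the two saddle point formulas the exponentials cancel, and we are left with
\[
\alpha(t)\beta(t)=(1+o(1))\,y^{3/2}Q/\Delta
\]
at the critical point. Put $t=v^2$ and $s=\sqrt y/v$. Then $\mathcal N$ is a function of $s$ alone, and differentiating \eqref{eq:crit} gives $dv/v=-\Delta\,ds/s$. Also $Q=(-v^2)^{j-k}F(-s^2)$. The leading term of \eqref{eq:Kint} thus becomes $-\frac1\pi\int s^2F(-s^2)\,ds$, taken along $C_r$ in reverse. This is $\kappa_r(F)$.

\emph{Case 3: $x=o(n)$.} Replace $(n,x)$ by $(n-2,x+1)$, keeping $j$, $k$ and the $z_d$ fixed. The $(i,l)$ term of \eqref{eq:Ksum} is multiplied by
\[
\frac{(l-x)(n'-1-i)}{(n'-l-\frac32)(i-x-\frac12)}=1-\frac{(n-\frac32)(i-l-\frac12)}{(n'-l-\frac32)(i-x-\frac12)}.
\]
So the double sum decreases by
\[
(n-\tfrac32)\sum_i\frac{\alpha_i}{i-x-\frac12}\;\sum_l\frac{\beta_l}{n'-l-\frac32}.
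\]
Suppose that $x+2\le j,k\le n'-2$. The second sum has nonnegative terms. The first is $\alpha(1)$ with $x+1$ in place of $x$ and the same $n'$, so it is positive. Thus $K(k,j)$ is monotone in $x$ when $n+2x$ is fixed. It lies between its values at $0$ and at $\lfloor\epsilon n\rfloor$, which are covered by Cases 1 and 2. Now let $\epsilon\to0$, noting that $r$ is continuous in $(N,\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Formula \eqref{eq:K0} is exact and holds for any $z$. Take $z_d=\tau$, $k=i+1$ and $j=i-1$. Then $B(s)$ is the binomial probability in the theorem, and the contribution of the half circle vanishes as $R_0\to\infty$. Substitute into \eqref{eq:intensity}.
\end{proof}

\section{The local limit and an area inequality}\label{sec:local}

From now on we scale lattice points by $1/n$, except when describing local configurations.

\begin{proposition}\label{prop:local}
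Let $x/n\to\chi$. Look at the crossings of an $(a,b)$-sheet near lattice points which converge, after scaling, to an interior point $N$ of the sheet with $\chi<|N|<\chi+1$. They converge in law to a stationary ergodic process on $\mathbb Z^2$. Its law depends only on $(a,b,r(N))$, and is unchanged when these three numbers are multiplied by a positive constant. Its density is
\[
\omega_r(a,b)=\frac{2(b-a)}\pi\int_r^\infty\frac{s^2\,ds}{(s^2+a^2)(s^2+b^2)};\qquad\text{in particular}\quad \omega_0(a,b)=\frac{b-a}{|a|+|b|}.
\]
\end{proposition}

\begin{proof}
Let the paths $z$ and $z'$ go around the two sides of an $M\times M$ box in steps $k+1,\dots,k+2M$, and agree elsewhere. A configuration in the box which reads $u_{i_1}\cdots u_{i_l}$ has probability
\[
(b-a)^l\,\partial_{i_1}\cdots\partial_{i_l}\Psi(z,z')/\Psi_0,
\]
where the divided differences act on $z_{k+1},\dots,z_{k+2M}$. Anything symmetric in these variables may be evaluated before taking the divided differences. This turns each row $d$ outside the box into $1/\Pi_d$. It also turns the common denominator of the rows inside the box into $\Pi_{k+2M}$. Those rows become combinations of $1/\Pi_d$ and $\zeta/\Pi_d$ for $k<d\le k+2M$, with polynomial coefficients which do not depend on $n$.

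In the basis $(f_j)$, the probability is therefore a divided difference of a determinant of size $2M$, whose entries are fixed affine functions of the nearby values of $K$. Proposition~\ref{prop:kernel} gives convergence. The limit is the same for any choice of base points, so it is stationary. Scale invariance follows from the homogeneity of $\kappa_r$, and the density from \eqref{eq:one}.

For ergodicity, add a second box translated by $dM(1,1)$, and let $z$ repeat periodically between the two. The determinant now has two diagonal blocks, one for each box. The other two blocks consist of fixed combinations of numbers $\kappa_r(T^{-d}F)$ and $\kappa_r(T^dF)$ respectively, where $T=(Y-a^2)^M(Y-b^2)^M$ and $F$ ranges over a finite set. The function $T(-s^2)$ is positive and increasing for $s\ge0$. By the two real formulas for $\kappa_r$, these numbers are $o(T(-r^2)^{-d})$ and $O(T(-r^2)^d)$ as $d\to\infty$. Each term of the determinant takes equally many entries from the two off-diagonal blocks. So the two boxes become independent, which implies ergodicity.
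\end{proof}

To pass to the global scale, set
\[
H_n(N,\ell)=\tfrac1n\,\big|J(nN)\cap(x,x+n\ell]\big|,\qquad0\le\ell\le1,
\]
at lattice points, and interpolate. These functions are uniformly Lipschitz. Their limits are \emph{height functions}, by which we mean Lipschitz functions $H$ such that:
\begin{itemize}
\item $H(N,0)=0$ and $H(N,1)=|N|-\chi$;
\item $H=0$ when $|N|=\chi$, and $H=\ell$ when $|N|=\chi+1$;
\item $H(N,\ell')-H(N,\ell)$ is nondecreasing in $N$ for $\ell<\ell'$.
\end{itemize}
Along a monotone path $P$, a height function is the distribution function of a measure on $[0,1]^2$ with uniform marginals. Let $\inv_H(P)$ be half the probability that two independent points from this measure form an inversion. It is continuous under uniform convergence of $H$.

We write $\nabla$ for the gradient in $N$. For almost every $N$, the map $\ell\mapsto\nabla H(N,\ell)$ is defined for rational $\ell$, and increases from $(0,\dots,0)$ to $(1,\dots,1)$. A given $\ell$ is a jump only for a null set of $N$, because $H$ is continuous in $\ell$. Fill the jumps with segments to get a continuous monotone curve $\Gamma_H(N)$. For such a curve in the plane, put
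\[
\Ar(\Gamma)=\int_\Gamma\xi_a\,d\xi_b-\xi_b\,d\xi_a=1-2\int_\Gamma\xi_b\,d\xi_a .
\]

\begin{lemma}\label{lem:area}
Suppose that a path $P$ is moved to $P'$ across a polygonal region $D$ of a sheet. Then $\int_D\Ar(\Gamma_H(N))\,dN=\inv_H(P')-\inv_H(P)$.
\end{lemma}

\begin{proof}
Take a rational partition $(\ell_i)$ of $[0,1]$, and let $H^i=H(\cdot,\ell_i)-H(\cdot,\ell_{i-1})$. The polygon with vertices $\nabla H(N,\ell_i)$ has $\Ar=\sum_{i<j}\det(\nabla H^i,\nabla H^j)$. By Stokes's theorem, the integral of this over $D$ is $\sum_{i<j}\big(\int_{P'}-\int_P\big)H^j\,dH^i$. The two terms measure the inversions between distinct parts of the partition. Let the mesh tend to zero.
\end{proof}

In the local limit, $|J(N')\setminus J(N)|$ is determined by the crossings in any box containing $N$ and $N'$, and it satisfies the triangle inequality. By Kingman's subadditive ergodic theorem \cite{Ki}, the limit
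\[
f(e)=\lim_{M\to\infty}\tfrac1M\,|J(Me)\setminus J(0)|,\qquad e\in\mathbb Z^2,
\]
exists in $L^1$. It is translation invariant, hence constant. The function $f$ is sublinear, vanishes on the negative quadrant, and satisfies $f(e)-f(-e)=e\cdot(1,1)$. So it is the support function of a convex set $\Bo_r(a,b)\subset[0,1]^2$, which contains $(0,0)$ and is symmetric about $(\frac12,\frac12)$. Let $\Gamma_r(a,b)$ be the half of its boundary which runs from $(0,0)$ to $(1,1)$ with $\xi_b\le\xi_a$.

\begin{lemma}\label{lem:body}
We have $\Ar(\Gamma_r(a,b))=\omega_r(a,b)$.
\end{lemma}

\begin{proof}
Scale a large box of the local limit to $[0,\frac12]^2$. Label its wires in order along the boundary path which runs first in direction $e_a$, and let $N^\ell$ be the point of that path with $|N^\ell|=\ell$. The height function converges uniformly in probability to $H(N,\ell)=\ell-f(N^\ell-N)$. As $\ell$ increases, $N^\ell-N$ turns from the negative quadrant to the positive one. So $\nabla H=\nabla f(N^\ell-N)$ traces $\Gamma_r(a,b)$. The inversions on the opposite boundary path are the crossings in the box. Apply Lemma~\ref{lem:area}.
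\end{proof}

Call a height function on a sheet \emph{admissible} if $\Gamma_H(N)\subset\Bo_{r(N)}(a,b)$ for almost every $N$. Admissibility is preserved by averaging. For admissible $H$, Lemma~\ref{lem:body} gives
\begin{equation}\label{eq:ineq}
\Ar(\Gamma_H(N))\le\omega_{r(N)}(a,b),\quad\text{with equality only if }\Gamma_H(N)=\Gamma_{r(N)}(a,b).
\end{equation}

\begin{lemma}\label{lem:adm}
On a sheet, every subsequential limit in law of $H_n$ is almost surely admissible.
\end{lemma}

\begin{proof}
The increment of the unscaled height function from $N$ to $N+Me$ is at most $|J(N+Me)\setminus J(N)|$. Average this over the lattice points of a macroscopic ball $U$, and let $n\to\infty$. By Proposition~\ref{prop:local},
\[
\E\Big(\int_U\big(e\cdot\nabla H(N,\ell)-f(e)\big)\,dN\Big)_+\le\int_U\E\,\Big|\tfrac1M|J(Me)\setminus J(0)|-f(e)\Big|\,dN,
\]
where $f$ and the right-hand expectation refer to the local limit at $N$. The right side tends to zero as $M\to\infty$. Now let $U$, $e$ and $\ell$ range over rational balls, integer vectors and rationals.
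\end{proof}

A \emph{sweep} moves the straight path in direction $e_{-1}$ to the straight path in direction $e_1$, across finitely many polygonal regions of sheets. The first path carries the identity and the last carries $w$. So the expected numbers of crossings in the regions add up to $L$, and by bounded convergence
\begin{equation}\label{eq:total}
\sum_D\int_D\omega_{r(N)}\,dN=\tfrac12 .
\end{equation}

\begin{proposition}\label{prop:rigid}
Let $H$ be admissible on the regions of a sweep. Suppose that it equals $\min(h,\ell)$ on the first path and $(h+\ell-1)_+$ on the last, where $h=|N|-\chi$. Then $\Gamma_H(N)=\Gamma_{r(N)}(a,b)$ almost everywhere in each region.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:area}, the integrals of $\Ar(\Gamma_H)$ add up to $\frac12$. Compare \eqref{eq:ineq} with \eqref{eq:total}.
\end{proof}

\section{The curves $\Gamma_r$}\label{sec:curve}

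With $\rho^2=p^2+r^2$ and the notation \eqref{eq:angles}, define
\begin{equation}\label{eq:xi}
\Xi_z=\frac1\pi\big(\arg(p+\ii r)-\sigma_z\psi_z\big).
\end{equation}

\begin{proposition}\label{prop:curve}
Let $a<b$ be nonzero. For $r=0$ and for almost every $r>0$, the curve $\Gamma_r(a,b)$ is traced by $(\Xi_a,\Xi_b)$ as $p$ runs from $+\infty$ to $-\infty$.
\end{proposition}

These curves do not depend on $x$, so we take $x=0$ throughout this section. This case has an extra symmetry, which yields a conservation law.

Let $Z=-Z$ contain $\pm1$ and at least one more pair. Let $H$ be a subsequential limit of $\E H_n$ on the simplex $\{N\in\mathbb R_{\ge0}^Z:|N|\le1\}$. By Lemma~\ref{lem:adm} it is admissible on every sheet.

Every sheet belongs to a sweep. Indeed, take a path to its corner whose straight pieces end at $0=N^0,N^1,\dots,N^k$. Let $P(i,z)$ follow it to $N^i$ and then continue in direction $e_z$. Then
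\[
P(0,-1),\dots,P(k,-1),\ P(k,a),\ P(k,b),\ P(k,1),\dots,P(0,1)
\]
is a sweep. By Proposition~\ref{prop:rigid}, for almost every $N$ the planar projections of $\Gamma_H(N)$ are the curves $\Gamma_{r(N)}(a,b)$.

A continuous monotone curve is determined by its planar projections. To see this, note that the parameters at which a coordinate takes a given value form an interval, and that pairwise intersecting intervals have a common point. So $\Gamma_H(N)$ depends only on $r=r(N)$, and we call it $\Gamma_r$. It is defined for $r=0$ and almost every $r>0$, compatibly with enlarging $Z$. Since $P_{-z}(w_0v)=P_z(v)$, the map $(\xi_z)\mapsto(1-\xi_{-z})$ reverses $\Gamma_r$.

Put $\delta(\xi)=\xi_{-1}-\xi_1$ and fix $0<c<1$. By convexity, $\{\delta>c\}$ is an arc of $\Gamma_r$. Let $\xi^+$ and $\xi^-$ be its first and last endpoints, and let $m=\xi^--\xi^+$. Put $m=0$ if the arc is empty. This happens for all large $r$, because $\max\delta\le\omega_r(-1,1)$. We regard these vectors as functions of $y=r^2$, and give them their values at $r=0$ when $y<0$.

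\begin{lemma}\label{lem:ode}
The distribution $(z^2+y)\,dm_z/dy$ does not depend on $z$. The same holds for $\xi^+$ on the interval $y<\operatorname{ess\,sup}\{y':m(y')\ne0\}$.
\end{lemma}

\begin{proof}
We have $\Sch_v(0,y_2,y_3,\dots)=0$ unless $v=1\times v'$, in which case it is $\Sch_{v'}(y_2,y_3,\dots)$. Also $\Sch_{(n,v')}=y_1^{n-1}\Sch_{v'}(y_2,y_3,\dots)$. So under $P_z$ we have $v=1\times v'$ if $z_1=-1$, and $v=(n,v')$ if $z_1=1$, with the same law for $v'\in S_{n-1}$. In the limit,
\[
H(N+\epsilon e_{-1},\ell)=\epsilon+H(N+\epsilon e_1,\ell-\epsilon).
\]
Thus $g:=1-\partial_\ell H$ equals $\delta(\nabla H)$ almost everywhere.

Extend $H$ to $\ell\in\mathbb R$ so that $g=0$ outside $[0,1]$. Let $g^\epsilon$ and $\xi^\epsilon$ be the averages of $g$ and $\nabla H$ over $[\ell,\ell+\epsilon]$. Then $g^\epsilon$ is Lipschitz and $\nabla g^\epsilon=-\partial_\ell\xi^\epsilon$. Since $\delta$ is linear, $g^\epsilon=\delta(\xi^\epsilon)$. For smooth $F$ with $F(0)=0$, the chain rule gives
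\[
\nabla\int_{-\infty}^{\ell_0}F(g^\epsilon)\,d\ell=-\int_{-\infty}^{\ell_0}F'(\delta(\xi^\epsilon))\,\partial_\ell\xi^\epsilon\,d\ell .
\]
For almost every $N$ the monotone curves $\xi^\epsilon$ converge to $\Gamma_H(N)$, since in the limit they cross each jump along a segment. Let $\epsilon\to0$, and then let $F'$ increase to the indicator of $(c,\infty)$. We obtain
\begin{equation}\label{eq:grad}
\nabla\int_0^{\ell_0}(g-c)_+\,d\ell=-\int\mathbf 1_{\delta>c}\,d\xi,
\end{equation}
where the integral runs along $\Gamma_{r(N)}$ from $0$ to $\nabla H(N,\ell_0)$.

Taking $\ell_0=1$ shows that $m$ is a gradient as a function of $N$. Next take a typical $N_0$ at which $m\ne0$. Then $g(N_0,\cdot)$ is bounded below by a number larger than $c$ near some $\ell_0$. As $g$ is nonincreasing in $N$, the same holds for all $N\le N_0$. On that set the right side of \eqref{eq:grad} is $\xi^+-\nabla H(N,\ell_0)$, so $\xi^+$ is a gradient there.

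Finally, the equation $\sum_zN_z(1+y)/(z^2+y)=1$ defines a smooth function $y(N)>-\min z^2$ on the open simplex. It satisfies $r^2=\max(y,0)$, and $\nabla y$ is a positive multiple of $(1/(z^2+y))_z$. Equality of mixed partial derivatives now gives both claims.
\end{proof}

\begin{lemma}\label{lem:S}
There is a random variable $S\in(0,1]$ with the following property. For $\rho>0$ let $c=\E\,(1+\rho^2S^2)^{-1}$. Then, for $r=0$ and almost every $r<\rho$,
\begin{equation}\label{eq:xiS}
\xi_z^+=1-\xi^-_{-z}=\frac12\,\E\Big[\frac{\rho^2S^2}{z^2+\rho^2S^2};\ \rho S\le r\Big]+\mathbf 1_{z<0}\,\E\,\frac{z^2}{z^2+\rho^2S^2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $c$, and take a weak-$*$ limit $m_0$ of $m_z$ as $z\to0$. By Lemma~\ref{lem:ode}, $(z^2+y)\,dm_z=y\,dm_0$. Write $M_c(s)=m_0(s^2)$, a compactly supported function with values in $[0,1]$. Integrating by parts gives, for $r=0$ and almost every $r>0$,
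\begin{equation}\label{eq:m}
m_z=\frac{r^2}{z^2+r^2}\,M_c(r)+\int_r^\infty M_c(s)\,d\frac{s^2}{z^2+s^2}.
\end{equation}
Thus $M_c$ is the almost everywhere limit of $m_z$, and it is nonincreasing in $c$.

Now take $r=0$ and $0<z\le1$. Since $\omega_0(-1,z)=1$, the coordinate $\xi_z$ stays at zero until $\xi_{-1}$ reaches $1$. Hence $\xi_z^+=0$ and $\xi_1^-=1-c$. For $0<\xi_1<1$, the convex curve $\Gamma_0(z,1)$ is a graph $\xi_z=\phi_z(\xi_1)\ge\xi_1$, and \eqref{eq:m} reads
\begin{equation}\label{eq:phi}
\phi_z(1-c)=\int_0^\infty M_c(s)\,d\frac{s^2}{z^2+s^2}.
\end{equation}
This is less than $1$ and continuous in $z$. It tends to $1$ as $z\to0$, because $\omega_0(z,1)\to1$.

Let $0<b<1$ and $1-c'=\phi_b(1-c)$. As $b$ varies, $c'$ takes every value in $(0,c)$. Scale invariance gives $\Gamma_0(bz,b)=\Gamma_0(z,1)$, and so $\phi_{bz}=\phi_z\circ\phi_b$. The Stieltjes transform is injective, so \eqref{eq:phi} implies $M_{c'}(s)=M_c(bs)$. Thus all the $M_c$ are dilates of one function. That function is nonincreasing, since $M_{c'}\ge M_c$, and its limit at $0$ is $1$. We may therefore write $M_c(s)=\PP(\rho S>s)$, where $S>0$ has essential supremum $1$. Taking $z=1$ in \eqref{eq:phi} gives the stated relation between $c$ and $\rho$, which is a bijection between $(0,1)$ and $(0,\infty)$.

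Equation \eqref{eq:m} now says that $m_z=\E[\rho^2S^2/(z^2+\rho^2S^2);\,\rho S>r]$. The reversal symmetry gives $\xi_z^++\xi_{-z}^+=1-m_z$. By Lemma~\ref{lem:ode}, $\xi^+_{-z}-\xi_z^+$ is constant for $r<\rho$. Together with $\xi_z^+=0$ for $r=0$ and $z>0$, this gives \eqref{eq:xiS}.
\end{proof}

\begin{lemma}\label{lem:arcsine}
The variable $S$ has the law of $S_*=\sin U$, where $U$ is uniform on $(0,\pi/2)$.
\end{lemma}

\begin{proof}
Let $T>0$ be independent of $S$, with $\PP(T\le u)=u^2/(1+u^2)$, and let $(S',T')$ be an independent copy of $(S,T)$. For $0<z<1$, Lemma~\ref{lem:S} shows that $\Gamma_0(z,1)$ is traced by $(\PP(zT/S\le\rho),\PP(T/S\le\rho))$. Lemma~\ref{lem:body} then says that
\[
\PP\Big(\frac{T'S}{TS'}\ge z\Big)=\frac{1+\omega_0(z,1)}2=\frac1{1+z}.
\]
By symmetry this holds for all $z>0$. Taking Mellin transforms, we get
\begin{equation}\label{eq:mellin}
\E S^\nu\;\E S^{-\nu}=\frac{\pi\nu}{\sin\pi\nu}\Big(\frac{\sin(\pi\nu/2)}{\pi\nu/2}\Big)^2=\frac{\tan(\pi\nu/2)}{\pi\nu/2},\qquad|\operatorname{Re}\nu|<1.
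\end{equation}
Since $\E S_*^\nu=\Gamma(\frac{1+\nu}2)/(\sqrt\pi\,\Gamma(1+\frac\nu2))$, the variable $S_*$ also satisfies \eqref{eq:mellin}.

Next we show that $F(u)=\PP(S\le u)$ is convex on $(0,1)$. Take three points in order on $\Gamma_r$, and let $\Delta_1,\Delta_2$ denote the successive increments. Convexity of $\Gamma_r(-1,z)$ and $\Gamma_r(z,1)$ gives $\Delta_1\delta\cdot\Delta_2\xi_z\ge\Delta_2\delta\cdot\Delta_1\xi_z$. Use the points \eqref{eq:xiS} with $\rho=r/u$, for typical $u_1<u_2<u_3<1$, and let $z\downarrow0$. For almost every $r$ we find
\[
\Delta_1\delta\cdot\Delta_2F\ge\Delta_2\delta\cdot\Delta_1F,\qquad\text{where }\delta=\E\,\frac{u^2}{u^2+r^2S^2}.
\]
Integrate against $r^{\nu-1}dr$ with $0<\nu<1$. By \eqref{eq:mellin} we have $\E S^{-\nu}<\infty$, so this replaces $\delta$ by a positive multiple of $u^\nu$. Letting $\nu\to1$ proves convexity.

By \eqref{eq:mellin}, $\E S^\nu\to0$ along the imaginary axis, so $S$ has no atom at $1$. Hence it has a nondecreasing density $F'$, which we extend by zero to the left. For $\operatorname{Re}\nu>-1$, the number
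\[
(1+\nu)\,\E S^\nu=\int_{[0,1)}(1-u^{1+\nu})\,dF'(u)
\]
has positive real part. The same is true for $S_*$. So $\log(\E S^\nu/\E S_*^\nu)$ is holomorphic on this half plane, with bounded imaginary part. By \eqref{eq:mellin} it is odd on the strip $|\operatorname{Re}\nu|<1$. It therefore extends to an odd entire function with bounded imaginary part, which must vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Put $S=\sin U$ in \eqref{eq:xiS}. For $z,p>0$ we have
\[
\int_0^{\arcsin(r/\rho)}\frac{\rho^2\sin^2u}{z^2+\rho^2\sin^2u}\,du=\arg(p+\ii r)-\sigma_z\psi_z .
\]
Also $\E\,z^2/(z^2+\rho^2S^2)=|\sigma_z|$ and $\psi_{-z}=\pi-\psi_z$. So $\xi^\pm=\Xi$, with $p=\pm\sqrt{\rho^2-r^2}$. By Fubini's theorem, for $r=0$ and almost every $r>0$, the curve $\Gamma_r$ contains $\Xi$ for almost every $p$. Since $\Xi$ traces a continuous curve with the same endpoints as $\Gamma_r$, the two coincide.
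\end{proof}

\section{The scaling limit}

We return to general $\chi$. First we record how $\eta$ varies. If $\chi=0$, then $\eta=r$ is nondecreasing in $N$. If $\chi>0$, then $v=\eta/r$ lies in $(-1,1)$, we have $r^2=(\gamma^2-1)/(1-v^2)$, and \eqref{eq:r} becomes
\[
\sum_z\frac{2N_z}{z^2(\gamma+v)+(1-z^2)(\gamma^2-1)/(\gamma-v)}=1 .
\]
The denominators increase from $2\chi$ to $2\chi+2$ with $v$. So $\eta$ has positive partial derivatives, and runs from $-\infty$ to $\infty$ along any monotone path. In both cases Proposition~\ref{prop:curve} applies at almost every point of a sheet.

Think of $(c,\theta)\in(0,1)^2$ as a wire. When $r(N)\le\rho$, say that it is \emph{below} $N$ if $\theta\in[\theta^+,\theta^-]$ modulo $1$. When $r(N)>\rho$, say that it is below $N$ if $\eta<0$. Let $\mathcal J(N)$ be the set of the remaining wires.

\begin{lemma}\label{lem:curves}
\begin{enumerate}
\item Definition~\ref{def:X} gives a continuous function, and $X_{c,\theta}(1)=1-X_{c,\theta}(-1)$.
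\item The set $\mathcal J(N)$ increases with $N$ and has area $|N|-\chi$. Up to a null set, $\mathcal J(\tau,h)=\{(c,\theta):X_{c,\theta}(\tau)\le h\}$.
\item For each Borel set $U$ of wires, $\nabla|U\cap\mathcal J(N)|\in\Bo_{r(N)}(a,b)$ almost everywhere on any sheet.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\Xi_z$ as a function of $r$ and $\rho$. Differentiating gives
\begin{equation}\label{eq:dxi}
\partial_r\Xi_z=\frac{r^2}{\pi p\,(r^2+z^2)},\qquad\partial_\rho\Xi_z=\frac\rho{\pi(\rho^2+z^2)}\Big(\sigma_z\psi_z-\frac rp\Big).
\end{equation}
The function $\widetilde\Xi=\frac1\pi(\arg(p+\ii\eta)-c\psi)$ is \eqref{eq:xi} with $(z,r)$ replaced by $(\gamma,\eta)$ and the same $p$, so it obeys the corresponding formulas. Put
\[
W=\sum_zN_z\Xi_z-\tfrac\gamma2\,\Xi_1-\tfrac12\,\widetilde\Xi .
\]
At fixed $c$, using $r\,dr=\eta\,d\eta$, we find
\[
dW=\sum_z\Xi_z\,dN_z+\frac\eta{\pi p}\Big(rG(r)-\frac{\gamma r+\eta}{2(1+r^2)}\Big)d\eta .
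\]
The last term vanishes by \eqref{eq:r}. At fixed $N$, the same identity, together with \eqref{eq:dxi} and $d\rho/dc=-(1+\rho^2)/(c\rho)$, gives $\partial_cW=\theta^\pm$. Hence
\begin{equation}\label{eq:key}
\nabla\theta^\pm=\partial_c\Xi .
\end{equation}

For $r>0$, the number $r/p-\sigma_z\psi_z$ has the strict sign of $p$. This is clear for $z=0$, and otherwise the number equals $\sigma_z(\tan\psi_z-\psi_z)$. For $r=0$ it has that sign or vanishes. So $\theta^+$ increases with $N$ and $\theta^-$ decreases. By \eqref{eq:theta}, as a monotone path passes through $\{r\le\rho\}$, the length of $[\theta^+,\theta^-]$ goes from $1$ to $0$. On a straight path both endpoints move strictly, except that one of them rests at an integer while $r=0$. This shows that $X_{c,\theta}(\tau)$ is well defined, that $\mathcal J$ increases, and that $\mathcal J(\tau,h)$ is as stated.

The graph of $X_{c,\theta}$ is closed, so the function is continuous. For $\chi>0$ this holds because $\{r\le\rho\}$ is a compact subset of $[-1,1]\times(0,1)$. For $\chi=0$ its closure also contains the line $h=0$ and the points $(\pm1,1)$, but $\theta^\pm$ tends to an integer there.

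At $\tau=\pm1$ we have $\eta=(2h-1)r$, and \eqref{eq:theta} becomes
\[
\theta^\pm(1,h)=\frac\psi{2\pi}-\frac{(2h-1)\psi_1}{2\pi\gamma},\qquad
\theta^\pm(-1,h)=\frac{\psi+\pi}{2\pi}+\frac{(2h-1)(\pi-\psi_1)}{2\pi\gamma}.
\]
Replacing $(h,p)$ by $(1-h,-p)$ fixes $r$, changes the sign of $\eta$, and exchanges these two expressions modulo $1$. This completes (1).

Finally, \eqref{eq:key} and a change of variables along each coordinate line give
\[
\nabla|U\cap\mathcal J(N)|=\int\mathbf 1_U\,d\Xi
\]
almost everywhere. The integral runs over the curve \eqref{eq:xi}, whose points are identified with the wires $(c,\theta^\pm)$. Taking $U$ to be all wires gives the area of $\mathcal J(N)$. Since $\Gamma_r(a,b)$ is half the boundary of a centrally symmetric convex set, $\int(e\cdot d\Xi)_+=f(e)$ for every $e$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X=X_{c,\theta}$, with $(c,\theta)$ uniform. By Lemma~\ref{lem:curves}, each $X(\tau)$ is uniform on $(0,1)$. All sheets in this proof have their corner at the origin.

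\emph{One time.} Fix $0<|\tau|<1$. The $(-1,\tau)$-sheet and the $(\tau,1)$-sheet form a sweep. By Lemma~\ref{lem:curves},
\[
H^*(N,\ell)=\big|\mathcal J(N)\cap\{X(-1)\le\ell\}\big|
\]
satisfies the hypotheses of Proposition~\ref{prop:rigid}. So does any subsequential limit $H$ of $H_n$, almost surely, and so does $\frac12(H+H^*)$. Hence $\nabla H$, $\nabla H^*$ and their midpoint all lie on $\Gamma_r(a,b)$.

On one of the two sheets, $a$ and $b$ have the same sign. There, by Proposition~\ref{prop:curve}, the curve $\Gamma_r(a,b)$ has a real analytic parametrization away from its endpoints, also when $r=0$. It is not straight, since $\omega_r>0$, so it contains no segment. Thus $\nabla H=\nabla H^*$, and $H=H^*$ on that sheet.

Restricting to the path in direction $e_\tau$, we find that the empirical law of $(X_i(-1),X_i(\tau))$ converges in probability to the law of $(X(-1),X(\tau))$. The random times of Section~\ref{sec:defs} make no difference here. They change the number of crossings before $\tau$ by $o(n^2)$ in probability, and each crossing moves two wires by one row.

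\emph{Several times.} Say that two curves \emph{recross} if their order changes between times $-1$ and $\tau$, and changes back by a later time $\tau'$. Wires of a reduced word never do this. We claim that for fixed nonzero $\tau<\tau'$, two independent copies of $X$ almost surely do not either.

On the $(a,b)$-sheet, label the wires by $X(a)$. Lemmas~\ref{lem:curves} and~\ref{lem:area} and inequality \eqref{eq:ineq} show that the orders of two copies at times $a$ and $b$ differ with probability at most $2\int\omega_r(a,b)\,dN$. Apply this to the three intervals cut out by $\tau$ and $\tau'$. By \eqref{eq:total}, the expected number of changes of order is at most $1$. There is always at least one, since $X(1)=1-X(-1)$. This proves the claim.

Now consider any law for the heights at finitely many times, including $-1$, which has uniform marginals and under which two independent samples do not recross. For rational $h$ and $h'$, consider the events
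\[
\{X(\tau)>h,\ X(\tau')<h'\}\qquad\text{and}\qquad\{X(\tau)<h,\ X(\tau')>h'\}.
\]
The essential infimum of $X(-1)$ on the first is at least its essential supremum on the second. So, given $X(-1)$, at most one of them has positive probability, almost surely. This means that, given $X(-1)$, the heights at the other times are coupled monotonically. Such a law is determined by its marginals $(X(-1),X(\tau))$.

This applies to $X$, and to every subsequential limit of the empirical laws of the wires. Hence the finite-dimensional distributions at nonzero times converge in probability.

\emph{Uniform convergence.} Given $\epsilon>0$, choose a grid of nonzero times such that, with probability greater than $1-\epsilon$, the curve $X$ varies by less than $\epsilon$ on every grid interval. With high probability, all but $\epsilon n$ wires then have all their grid increments less than $\epsilon$. Call these wires good. A crossing is never undone. So within a grid interval, a good wire can cross only wires which are not good, or which start the interval within $2\epsilon n$ rows of it. It therefore moves by at most $5\epsilon n$ rows during the interval. Together with the finite-dimensional convergence, this proves (1).

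\emph{Crossings.} A uniformly chosen crossing is the crossing of a uniformly chosen pair of wires. Almost surely, the difference of two independent copies of $X$ is nonzero at all rational times, and changes sign once among them. So if a pair of wires converges to such a pair of curves, its crossing converges to the point where the sign changes. That point has height in $(0,1)$. By (1), the measure in (2) converges in probability to a deterministic measure which gives no mass to $h\in\{0,1\}$.

This measure is also the limit of the expectations, for which we may use the random times. By \eqref{eq:intensity} and Proposition~\ref{prop:kernel}, for each $\tau\ne0$ the expected density at time $\tau$ converges, locally uniformly in $h\in(0,1)$, to
\[
\frac{4(\chi+h)}\pi\int_r^\infty\frac{s^2\,ds}{(s^2+\tau^2)^2}=\frac{2(\chi+h)}\pi\Big(\frac r{r^2+\tau^2}+\frac1\tau\arctan\frac\tau r\Big).
\]
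Its total mass at each time is $\frac12$, so bounded convergence in $\tau$ proves (2).
\end{proof}

\section{Future work}

Theorem~\ref{thm:main} does not cover $x/n\to\infty$. Our curves tend to those of the uniform model as $\chi\to\infty$, and we expect that limit to hold throughout this regime. The crossings on a sheet become sparse there, so a proof would need a continuous-time version of Proposition~\ref{prop:local}.

We have also treated only the reverse permutation. Lemma~\ref{lem:det} relies on its staircase shape. A substitute for that lemma might lead to explicit limits for the other dominant permutations which the growth process of \cite{Y} can reach.

Finally, it would be interesting to prove Theorem~\ref{thm:exact} bijectively, using Little bumps.

\end{document}
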